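# Min-Max Optimization in Fixed Dimension: PPAD-Completeness Begins at Three Variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that finding a stationary point of a smooth min-max problem on a box is PPAD-complete with only three variables in total. Earlier PPAD-hardness proofs for product constraints need unboundedly many variables, and in fixed dimension only CLS-hardness was known. For black-box reductions, three is optimal: with one variable per player, the problem is not PPAD-hard. In the same model, the two-variable problem is also not in PLS, and hence not in CLS.

## 1. Introduction

An instance of MinMax$(d_1,d_2)$ consists of a number $\varepsilon>0$, written in binary, and a polynomial-time machine that evaluates $f:[0,1]^{d_1}\times[0,1]^{d_2}\to[-1,1]$ and $\nabla f$. Both are promised to be 1-Lipschitz. The task is to find an *$\varepsilon$-stationary point*, meaning a point whose *gap*
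$$\max\Big\{\max_{x'}\ \nabla_xf(x,y)\cdot(x-x'),\ \ \max_{y'}\ \nabla_yf(x,y)\cdot(y'-y)\Big\}$$
is at most $\varepsilon$. By rescaling, we may use any box and any Lipschitz bounds of polynomial bit length. In fixed dimension, grid search takes $\mathrm{poly}(1/\varepsilon)$ evaluations, so the relevant regime is exponentially small $\varepsilon$.

### Previous results

Daskalakis, Skoulakis and Zampetakis [DSZ] proved membership in PPAD, and PPAD-hardness when the players' constraints are coupled.

For product constraints in growing dimension, Bernasconi and Castiglioni [BC] proved PPAD-hardness. Bernasconi, Castiglioni, Celli and Hollender [BCCH1] then proved an exponential query lower bound. PPAD-hardness was extended to quadratic objectives in [BCCH2, APSY].

In fixed dimension, the best known hardness is for CLS = PPAD ∩ PLS. When one player has at least two variables, this follows from Fearnley, Goldberg, Hollender and Savani [FGHS]. Kalavasis, Patsilinakos, Skoulakis and Zampetakis [KPSZ] recently proved it for MinMax$(1,1)$, and noted that the reduction of [BC] does not extend to constant dimension. This left a gap between CLS and PPAD in every fixed dimension.

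### New results

**Theorem 1.** MinMax$(d_1,d_2)$ is PPAD-complete for all fixed $d_1,d_2\ge1$ with $d_1+d_2\ge3$.

In a *black-box reduction*, each query to the target instance is answered by a decision tree over the source instance. Each target solution is decoded by such a tree as well. The reduction is *efficient* if the tree depths, and the logarithm of the target's size, are polylogarithmic in the source's size. The size of a MinMax instance is taken to be $1/\varepsilon$.

**Theorem 2.**

(a) There is no efficient black-box reduction from End-of-Line to MinMax$(1,1)$.

(b) Every black-box reduction from MinMax$(1,1)$ to local search has depth $\varepsilon^{-\Omega(1)}$.

Thus, in the black-box model, the two-variable problem is neither PPAD-complete nor in CLS. Some restriction of the model is unavoidable at present, since the white-box version of either statement would imply P ≠ NP.

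### The main idea

The reduction of [BCCH1], building on [BC] and [FGHS], puts a hard *inner* Brouwer instance into every node of a hard *outer* instance. This allows a gadget that is topologically impossible, because any point where the gadget fails solves the inner instance. An unknown term is absorbed by replicating the gadget along an arithmetic progression of offsets. Each node and each offset costs new variables.

We use the same idea, but our nodes are cells of a plane and our offsets are parallel ridges along a single coordinate. The impossible gadget is a wall that opens without creating a critical point. Each cell contains a pit enclosed by such a wall, and a saddle. The openings let us cancel each saddle against the pit of the next cell on an End-of-Line path.

### A step function

Let $S(t)=0$ for $t\le0$, let $S(t)=1$ for $t\ge1$, and let $S'(t)$ be proportional to $(t(1-t))^{10}$ in between. Then $S$ is $C^{10}$ and $S(1-t)=1-S(t)$. The derivative $S'$ is unimodal, with maximum between 1 and 4.

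## 2. Three variables

We prove hardness for a minimizing variable $x\in\mathbb R^2$ and a maximizing variable $z\in\mathbb R$. The other cases follow by negating $f$ and adding unused variables. Membership is in [DSZ]. In this section, $c$ denotes a positive absolute constant.

### 2.1 The inner and outer instances

Chen and Deng [CD] proved the following problem PPAD-complete. A circuit colours a square grid with $\{0,1,2\}$. The left side has colour 1, the rest of the top side has colour 2, and the rest of the boundary has colour 0. The task is to find a *bad* unit square, one whose corners show all three colours.

Duplicate the top row, then add a column of 0s on each side and a row of 0s at the bottom. This creates no bad square. The grid is now $\{0,\dots,N\}^2$. Three sides have colour 0, the top row reads $0,1,2,\dots,2,0$, and no bad square touches the boundary.

**The outer graph.** Cut the square with lower-left corner $(i,j)$ along its antidiagonal, into a lower triangle $L_{ij}$ and an upper triangle $U_{ij}$. A *door* is a triangle side coloured $\{1,2\}$. Exactly one door lies on the boundary.

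Direct the crossings of all doors so that colour 1 is always on the same hand and the boundary door is crossed inward, into a triangle $v_0$. Each triangle then has at most one incoming and one outgoing door. Call a triangle *active* if it has a door. An active triangle has both kinds of door unless it is trichromatic. The interior doors are the *edges* of our graph.

Tile the $x$-plane with $24\times24$ cells. Assign $L_{ij}$ to cell $(2i+j,j)$ and $U_{ij}$ to cell $(2i+j+1,j)$. Adjacent triangles get cells that share a side. Translate so that the cell of $v_0$ is centred at $x=0$.

There are six *types* of edge, given by the shape of the tail triangle and the side crossed. Distinct edges of the same type have no common endpoint.

**The inner phase.** Let $a\in\mathbb R/\mathbb Z$. Draw a second copy of the grid on the rectangle $(a,z)\in[\frac13,\frac23]\times[4,5]$. To *interpolate* corner values on a grid square, use bilinear interpolation with local coordinates $u,v\in[0,1]$ replaced by $S(u),S(v)$.

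Regard colour $k$ as $k/3\in\mathbb R/\mathbb Z$. On a square that is not bad, lift the corner colours to reals within $1/3$ of each other and interpolate. This defines $\theta(a,z)\in\mathbb R/\mathbb Z$ consistently across shared sides. Let $\omega(a,z)$ interpolate the values 0 at corners of bad squares and 1 at all other vertices.

The top row $\theta(\cdot,5)$ has a real lift running from 0 to 1. For $5\le z\le6$, deform this lift linearly to
$$\vartheta(a)=S(3a-1),$$
with weight $S(z-5)$. Set $\theta=\vartheta$ for $z\ge6$, and $\theta=0$ for $a\notin[\frac13,\frac23]$. Set $\omega=1$ outside the rectangle. Then $|\theta_z|\le4N$ wherever $\theta$ is defined.

### 2.2 The function in one cell

In an active cell, use polar coordinates $(r,a)$ about the centre, with angle $2\pi a$. The vertical line $r=0$ is the *axis* of the cell. Define
$$\rho(r)=S(1-4|r-6|),\qquad P(r)=\sum_{k\in\mathbb Z}S(1-4|r-k|),$$
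$$\mu(r)=S(25-4r),\qquad b_1(r)=S(24-4r),\qquad b_0(r)=(1-r^2/36)\,b_1(r),$$
$$\chi(r)=S(r-1)S(11-r),\qquad \psi(a)=S(8a-1)S(7-8a),$$
$$\varphi(r)=r+400N\big[(r-8)_+^{11}-(4-r)_+^{11}\big].$$
Here $\rho=\mu-b_1$ is a circular wall and $P$ is a periodic family of ridges. We have $\varphi(r)=r$ on $[4,8]$, and $\varphi'\ge400N$ wherever $\chi'\ne0$.

Define $E(r,a,z)$ and an auxiliary function $W$ as follows.

| Range of $z$ | Definition | Effect |
|---|---|---|
| $[0,1]$ | $E=S(z)\mu$ | raise a plateau |
| $[1,2]$ | $E=\mu-S(z-1)b_0$ | dig a pit |
| $[2,3]$ | $E=\mu-b_0-S(z-2)(b_1-b_0)$ | flatten its floor |
| $[3,9]$ | $E=(1-\psi)\rho+\psi W$ | open the wall |
| $[9,89]$ | $E=E(r,a,9)\big(1-S(\frac{z-9}{80})\big)$ | return to zero |

| Range of $z$ | Definition | Effect |
|---|---|---|
| $[3,4]$ | $W=\rho+S(z-3)(\chi P(\varphi)-\rho)$ | add ridges |
| $[4,8]$ | $W=\chi\,\omega\,P(\varphi-\theta)$ | shift the ridges |
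| $[8,9]$ | $W=W(r,a,8)+S(z-8)(\chi-W(r,a,8))$ | fill the valleys |

On bad squares, where $\theta$ is undefined, set $W=0$. Set $E=0$ for all other $z$ and outside active cells. The function $E$ is $C^2$: the pieces agree to high order, and $\omega$ vanishes to high order on bad squares.

On the box $[-100N,100N]^2\times[-2,104]$, put
$$F(x,z)=w(z)+S(z-100)S(102-z)|x|^2+10E(x,z),\qquad w(z)=z-\tfrac1{11}(z-100)_+^{11}.$$
For $z\le100$, this is $z+10E$. For $z\ge100$, the derivative $\partial_zF$ has the sign of $w'$ and at least its magnitude. The only critical point there is $s_*=(0,101)$. Also $F(0,102)<0$.

Within an active cell, $F$ depends on $N$ and on the colouring only in the closed set
$$X=\{3\le z\le9,\ \tfrac18\le a\le\tfrac78,\ r\in[1,4]\cup[8,11]\}\ \cup\ \{4\le z\le6,\ \tfrac13\le a\le\tfrac23,\ 1\le r\le11\}.$$
Call a point of an active cell *exposed* if $r\ge1$ and $(a,z)$ lies in a grid square that meets a bad square. An exposed point yields a solution.

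**Lemma 3.** Consider an active cell $v$.

(i) For $z\le3$, the function $F$ has exactly two critical points, $s_v$ and $m_v$. They lie on the axis, at heights $1<z_s<z_m<2$, and satisfy $F(s_v)>11$ and $1<F(m_v)<2$. At both points, $D_x^2F$ is positive definite.

(ii) For $3\le z\le100$, every point that is not exposed has $|\nabla F|\ge c/N$.

*Proof.* (i) We have $\partial_zF\ge1$ if $z\le1$, if $z=3$, or if $r\ge6$. If $1<z<3$ and $0<r<6$, then $\partial_rF>0$, because $b_0'<0$ and $b_1'\le0$.

On the axis, $F=z+10-10S(z-1)$ for $1\le z\le2$, and $F=z$ for $2\le z\le100$. The derivative along the axis has exactly two zeros, a local maximum followed by a local minimum. This gives the stated values. At these points, $D_x^2F=\frac{20}{36}S(z-1)I$.

(ii) On $[3,4]$ and $[8,9]$, the function $E$ is nondecreasing in $z$. On $[9,100]$, we have $\partial_zF\ge1-40/80$. On $[4,8]$, we have $\partial_zE=0$ outside $(a,z)\in[\frac13,\frac23]\times[4,6]$.

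Near any remaining point that is not exposed, $F=z+10\chi P(\varphi-\theta)$. The vector field $V=\partial_z+(\theta_z/\varphi')\partial_r$ annihilates $\varphi-\theta$. Hence
$$VF=1+10\chi'P\,\frac{\theta_z}{\varphi'}\ \ge\ 1-\frac{10\cdot4\cdot4N}{400N}>\frac12 .$$
Since $|V|\le1+4N$, the claim follows. ∎

The next lemma says that the wall has nevertheless opened. For $\ell\in(6,8)$, let $p_\ell$ be the axis point between $s_v$ and $m_v$ at which $F=\ell$. Let $q_\ell$ be the axis point with $z=\ell$.

**Lemma 4.** Let $v,v'$ be adjacent active cells and let $\ell\in(6,8)$. There is a path in $\{F=\ell\}$ from $p_\ell$ of $v$ to $q_\ell$ of $v'$ with the following properties. It stays over the interior of the union of the two cells, avoids both copies of $X$ and all critical points, and meets the axes only at its ends.

*Proof.* Start at $q_\ell$ in either cell and stay in the plane $z=\ell$.

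1. Move along $a=0$ from $r=0$ to $r=5.5$.
2. Follow the spiral $r=5.5+\vartheta(a)$ for $0\le a\le1$.
3. Move along $a=0$ from $r=6.5$ to $r=11.5$.

On the radial parts, $E=\rho=0$. On the spiral, $P(\varphi-\theta)=P(5.5)=0$, and $\rho=0$ wherever $\psi\ne1$. So $F=\ell$ throughout. The two cells' exit points can be joined within this plane, outside the discs $r\le11$.

It remains to connect $p_\ell$ to this path. Work in the half-plane $a=0$, and let $z$ increase from the height of $p_\ell$ towards $\ell$. As $r$ runs over $[0,6]$, the value of $F$ increases from at most $\ell$ to $z+10>\ell$. The increase is strict for $z<3$, and $F=z+10\rho(r)$ for $z\ge3$. So $F=\ell$ has a unique solution $r(z)$, which is continuous in $z$. It is positive after the start and tends to $5.75$ as $z\to\ell$. From there, move to $r=5.5$ in the plane $z=\ell$.

All these points avoid $X$, and none is critical, by Lemma 3. ∎

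### 2.3 Cancelling critical points

The next lemma is a special case of Morse's cancellation theorem (see [Mil]). We give a direct proof.

**Lemma 5.** Let $\gamma:[0,1]\to\mathbb R^3$ be an embedded $C^9$ arc, let $F$ be $C^{10}$ near it, and put $g=F\circ\gamma$. Suppose that:

- $g'(0)>0$, $g'(1)>0$, and $g(u)>g(0)$ for all $u>0$;
- near each zero of $g'$, the arc is a vertical segment on which $\nabla_xF=0$ and $D_x^2F$ is positive definite.

Let $U$ be a compact neighbourhood of the arc containing no critical point off the arc. Then there is a $C^2$ spline $\kappa$ with rational data, supported in the interior of $U$, such that $F+\kappa$ has no critical point in $U$.

*Proof.* We first find $G\le g$ with $G'>0$ and $G=g$ near both ends. Let $G_0$ equal $g$ near 0 and afterwards have positive derivative so small that $G_0\le g$. Let $\zeta$ be a smooth step from 0 to 1, placed strictly inside a final interval on which $g'>0$. Set $G=(1-\zeta)G_0+\zeta g$. Then
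$$G'=(1-\zeta)G_0'+\zeta g'+\zeta'(g-G_0)>0.$$

Where $g'\ne0$, let $\Pi(u)=\ker dF(\gamma(u))$. Near the zeros of $g'$, this plane is horizontal. So $\Pi$ extends to a plane field along the whole arc, transverse to it. Choose an orthonormal frame $e_1,e_2$ of $\Pi$, and for $\xi\in\mathbb R^2$ put
$$\Phi(u,\xi)=\gamma(u)+\xi_1e_1(u)+\xi_2e_2(u)+Cg'(u)|\xi|^2\gamma'(u).$$
At $\xi=0$, the function $F\circ\Phi$ has zero $\xi$-gradient, and its $\xi$-Hessian is
$$D^2F|_{\Pi(u)}+2Cg'(u)^2I.$$
By compactness, this is positive definite for all $u$ once $C$ is large. So for small $\eta>0$, the map $\Phi$ embeds $[0,1]\times\{|\xi|\le2\eta\}$ in the interior of $U$. On this tube, $F\circ\Phi$ has positive radial derivative whenever $\xi\ne0$.

Define
$$\kappa(\Phi(u,\xi))=-(g(u)-G(u))\,S(1-|\xi|/\eta),$$
and $\kappa=0$ off the tube. The radial derivative of $F+\kappa$ is still positive for $\xi\ne0$. Along $\xi=0$, the $u$-derivative is $G'>0$. Thus $F+\kappa$ has no critical point in $U$.

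This property survives small $C^1$ perturbations, so we may replace $\kappa$ by a rational spline approximation. ∎

Fix $z_-\in(z_s,z_m)$ such that $F<2$ on the axis between $z_-$ and $z_m$. To each edge $(v,v')$ of type $i\in\{1,\dots,6\}$, assign the level $\ell=6+i/4$ and the following path.

1. Go up the axis of $v$ from $z=0$, through $s_v$, to $p_\ell$.
2. Follow the path of Lemma 4.
3. Go down the axis of $v'$ from $q_\ell$, through $m_{v'}$, to $z_-$.

Use translates of one model path for all edges of a given type. To the boundary door, assign the axis of $v_0$, traversed from $z=102$ down through $s_*$ and $m_{v_0}$ to $z_-$.

*These paths are pairwise disjoint.* Each axis carries at most one upward part and one downward part. These two are disjoint, because $p_\ell$ lies below $z_-$. Middle parts meet axes only at their own ends. Two middle parts of different types lie in different level sets, and two of the same type lie over disjoint pairs of cells.

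Only finitely many relative positions of nearby paths occur. So the paths stay a fixed positive distance from each other and from every copy of $X$.

Next we tilt each middle part. Smooth it within its level surface, and parametrize it as $\beta:[0,1]\to\{F=\ell\}$, constant near both ends. Let $\Psi_t$ be the flow of $\nabla F/|\nabla F|^2$, which preserves the axes near $p_\ell$ and $q_\ell$. Replace $\beta$ by
$$u\mapsto\Psi_{\eta(1-2u)}(\beta(u)),$$
and shorten the axis parts to match. Now $F$ has negative derivative all the way from $s_v$ to $m_{v'}$. For a small constant $\eta$, the paths become embedded arcs, remain separated, and satisfy the hypotheses of Lemma 5.

Apply Lemma 5 in disjoint closed $\delta$-neighbourhoods of the arcs, for a small constant $\delta<1$. On these neighbourhoods, $F$ does not depend on the instance. So only **seven fixed splines** are needed, and they can be built into the reduction. Let $F^*$ be $F$ plus the appropriate translated spline for each door.

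### 2.4 Proof of Theorem 1

We claim that every point of gap less than $c/N$ for $F^*$ is exposed or lies in the cell of a trichromatic triangle. Consider any other point.

- Suppose it lies in one of the $\delta$-neighbourhoods. Then $|\nabla F^*|\ge c$, by compactness of the seven models. The point is at distance at least 1 from the boundary of the box, so its gap is at least $\|\nabla F^*\|_\infty$.
- Suppose it lies outside them and $z\le100$. The neighbourhoods cover the $\delta$-balls about $s_v$ and $m_v$ in every active cell that is not trichromatic. So in an active cell with $z\ge0$, Lemma 3 and compactness give gap at least $c/N$. Elsewhere $\partial_zF^*=1$, and the gap is at least 4.
- Suppose it lies outside them and $z\ge100$. Its distance from $s_*$ is then at least $\delta$. If $|z-101|\ge\delta/2$, the deviation $z'=101$ gains at least $c$. Otherwise $|x|\ge\delta/2$, and the deviation $x'=0$ gains at least $|x|^2$.

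This proves the claim, so every point of small gap yields a bad square.

The derivatives of $F^*$ up to order two are bounded by $N^{O(1)}$. Its values can be approximated to $b$ bits in time $\mathrm{poly}(b,\log N)$, using $O(1)$ colour queries.

To obtain exact rational evaluation, take a mesh $h=N^{-C}$ for a large constant $C$. Form the tensor cubic B-spline whose coefficients are the mesh values of $F^*$, rounded to accuracy $h^2$. Its gradient differs from $\nabla F^*$ by at most $hN^{O(1)}$, and its Hessian is bounded by $N^{O(1)}$. So the claim holds for this spline with $c/2$ in place of $c$. Rescaling gives a valid instance with $\varepsilon=N^{-O(1)}$. ∎

## 3. Two variables are not enough

We prove that MinMax$(1,1)$ has a solution by an extremal argument that does not count. A reduction from End-of-Line would then give short bounded-depth proofs of the pigeonhole principle, which do not exist.

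This use of proof complexity follows [BM]. Nguyen and Cook [NC] gave a proof without counting for a form of the Jordan curve theorem. The "kinks" below are the pairs of one-dimensional persistence, tracked through transpositions as in [CEM].

### 3.1 A combinatorial lemma

A *movie* consists of positive integers $h_t(j)$ and signs $s_t(j)\in\{+,-\}$, for $0\le t\le T$ and $0\le j\le M$. The entries of each row $h_t$ are distinct. We add sentinels $h_t(-1)=h_t(M+1)=0$. A position $j\in[0,M]$ is a *turn* at time $t$ if its entry is above both neighbours or below both. We require:

- **(M1)** Between consecutive rows, at most one entry changes, and at most one pair of entries swaps order.
- **(M2)** If $j$ is a turn at time $t$, then $s_{t'}(j')=s_t(j)$ whenever $|t'-t|\le1$ and $|j'-j|\le1$. In the steps into and out of time $t$, entry $j$ can move only in the direction of this sign.
- **(M3)** All turns have sign $-$ at time 0 and sign $+$ at time $T$.

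**Lemma 6.** No movie exists.

*Proof.* A *kink* in a row $h$ consists of four distinct positions $(p,a,b,q)$, in increasing or decreasing order, such that
$$h(p)<h(b)\le h(j)\le h(a)<h(q)$$
for every $j$ strictly between $p$ and $q$. Its peak $a$ and trough $b$ are turns. Its *size* is $h(a)-h(b)$. It is *mixed* if $a$ and $b$ have different signs.

*Observation.* Suppose that $a$ and $c$ have different signs and swap order in one step. Suppose also that they are the two highest entries of an interval whose endpoints are lower than all entries from $a$ to $c$. Then there is a mixed kink just before or just after the step. Its peak is the lower of $a$ and $c$, and its trough lies between them.

To see this, note that $a$ and $c$ are not adjacent, by (M2). Let $b'$ be the lowest position between them. At the time when $a$ is lower than $c$, walk from $a$ away from $c$, to the first position $p'$ that is lower than $b'$. Then $(p',a,b',c)$ is a kink. At the other time there is likewise a kink $(p'',c,b',a)$. By (M2), the signs of $a,b',c$ do not change in the step. So one of the two kinks is mixed.

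By (M3), the sign of the global maximum changes at some step. By (M2), its position changes too. The Observation, with the sentinels as endpoints, shows that a mixed kink exists.

Take a mixed kink of least size over all times. Reversing time and flipping all signs preserves (M1)–(M3). So we may assume that its peak $a$ has sign $-$ and its trough $b$ has sign $+$. Among kinks with this size and these signs, take $(p,a,b,q)$ at the latest time $t$. By (M3), $t<T$. Write $h=h_t$ and $h'=h_{t+1}$. Then $h'(a)\le h(a)$ and $h'(b)\ge h(b)$.

By our choice, $h'$ has no kink with peak $a$ and trough $b$. So $a$ or $b$ must swap order with another position in the interval from $p$ to $q$. They cannot swap with each other: they would then be consecutive in value, hence adjacent in position, contrary to (M2).

Suppose that $a$ swaps with $c$. The case of $b$ is symmetric under negating heights and signs, since below we only use that the sentinels lie outside the range of the entries. There are three cases.

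*Case 1: $c$ lies strictly between $b$ and $q$.* Then $(p,a,b,c)$ is a kink of $h'$, a contradiction.

*Case 2: $c=q$.* Then $q$ moved down and is now just below $a$ in value. Let $q'$ be the first position beyond $q$ whose entry is outside $[h'(b),h'(a)]$. If it is above this range, then $(p,a,b,q')$ is a kink of $h'$, a contradiction. If it is below, then $(q',q,b,a)$ is a kink of $h'$. Its peak $q$ has just moved down, so it has sign $-$. This is a smaller mixed kink, again a contradiction.

*Case 3: $c$ lies strictly between $p$ and $b$.* Then $(p,c,b,q)$ is a kink of $h'$. If $c$ has sign $-$, this kink is mixed, and it is smaller because $h'(c)\le h(c)<h(a)$. If $c$ has sign $+$, apply the Observation to the interval from $p$ to $b$. It gives a mixed kink with peak at most $h(a)$ and trough strictly above $h(b)$. Both outcomes contradict minimality. ∎

### 3.2 From a function to a movie

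Let $M=\Theta(1/\varepsilon)$ be a power of two with $M\varepsilon$ sufficiently large. Put $x_i=i/M^2$ and $y_j=j/M$. Let $A(i,j)$ be an integer within 1 of $M^4(f(x_i,y_j)+2)$, and set
$$H(i,j)=2(M+1)A(i,j)+2j.$$

In *stage* $i=0,\dots,M^2-1$, change the row $H(i,\cdot)$ into $H(i+1,\cdot)$, one entry at a time. Move each entry through the odd integers between its old and new values. Pad with idle steps so that every entry takes the same number of steps. During stage $i$, give position $j$ the sign of $H(i+1,j)-H(i,j)$, with $+$ for zero. Assign a time between two stages to the later one.

Resting entries are even and have distinct residues modulo $2(M+1)$. Each step passes at most one even number. So the entries of each row are distinct and (M1) holds. Every height and sign is computed from two values of $f$, and all numbers involved are at most $M^{O(1)}$.

**Lemma 7.** If a turn $j$ in stage $i$ violates (M2) or (M3), then $(x_i,y_j)$ is $\varepsilon$-stationary.

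*Proof.* During stage $i$, entry $j'$ divided by $2(M+1)M^4$ equals $f(x_i,y_{j'})+2+O(M^{-2})$. So at an interior turn, $|\partial_yf|=O(1/M)$. At a turn $j\in\{0,M\}$, the inward $y$-derivative is at most $O(1/M)$. Either way, the maximizer gains at most $\varepsilon$.

If the point is not $\varepsilon$-stationary, the minimizer must therefore gain more than $\varepsilon$. Hence $|\partial_xf|>\varepsilon$, with sign $-$ in the first stage and sign $+$ in the last. Within distance $3/M$, this derivative keeps its sign and has magnitude at least $\varepsilon/2$. Since $M^2\varepsilon/2>2$, rounding does not change the signs of the nearby differences. So (M2) and (M3) hold at this turn. ∎

### 3.3 Proof of Theorem 2(a)

We use two published theorems.

- **Paris–Wilkie** [PW; Kra, §9.1]. Suppose a bounded formula $\phi(U)$ with extra relation symbols is provable for all $U$ in arithmetic with induction for bounded formulas. Then its propositional translations have constant-depth Frege proofs of size $U^{O(1)}$.
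- **The pigeonhole lower bound** [PBI, KPW]. Consider the clauses saying that variables $X_{ij}$ describe a bijection between $n+1$ pigeons and $n$ holes. For each fixed depth, their Frege refutations have size $2^{n^{\Omega(1)}}$.

Represent a movie by relations for "$h_t(j)=v$" and "$s_t(j)=+$", with all numbers at most $U$. Being a mixed kink of a given size is a bounded formula in these relations. The proof of Lemma 6 uses only comparisons, subtraction, and choices of least or greatest numbers satisfying bounded formulas. So it is a proof by bounded induction. The movie axioms therefore have constant-depth refutations of size $U^{O(1)}$. Each individual axiom concerns $O(1)$ heights and signs.

Now consider maps $\pi:\{0,\dots,n\}\to[n]$ and $\pi':[n]\to\{0,\dots,n\}$. We seek $i$ with $\pi'(\pi(i))\ne i$, or $j$ with $\pi(\pi'(j))\ne j$. This is a special case of End-of-Line, with successor $\pi$, predecessor $\pi'$ and source 0. Suppose it reduces to MinMax$(1,1)$ with depth $D$, where $D$ and $\log(1/\varepsilon)$ are polylogarithmic in $n$.

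Each height and sign in §3.2 is then computed by a decision tree of depth $O(D)$. Represent both answers "$\pi(i)=j$" and "$\pi'(j)=i$" by $X_{ij}$. In the refutation of the movie axioms, replace each variable by the disjunction of the tree branches that make it true.

Each substituted axiom can be derived from the bijection clauses, as follows. Evaluate the $O(1)$ trees that it involves. If the axiom is violated, decode the point named by Lemma 7 and check the output with two more queries. Every branch of this combined tree extends to a full input, on which the reduction is correct. So every violating branch contains a solution, and hence contradicts a bijection clause. Case analysis over the combined tree gives a constant-depth derivation of size $U^{O(1)}n^{O(D)}$.

We obtain a constant-depth refutation of the bijection clauses of size $2^{\mathrm{polylog}(n)}$, contradicting the lower bound. ∎

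## 4. Two variables are beyond local search

We define a search problem that is hard for local search, and embed it in MinMax$(1,1)$. It is a variant of the coloured local search problem of [KST], arranged so that it can be drawn in the plane.

### 4.1 The Conveyor problem

Fix a large integer $R$. The *slots* are the pairs $(t,j)$ with $0\le t\le R$ and $-R\le j\le(t+1)R$. Each slot holds a set $C_t(j)\subseteq[R]$.

- The *source* $(0,0)$ holds the empty set.
- An *inner* slot, with $0<t<R$ and $0\le j\le tR$, holds an arbitrary set, given by $R$ bit variables.
- Every other slot holds a singleton, given by one *pointer* variable in $[R]$.

There are also shift variables $\sigma_1,\dots,\sigma_R\in\{0,\dots,R\}$. The shift $\sigma_t$ links each slot $(t-1,j)$ to $(t,j+\sigma_t)$. A *solution* is a link together with an element $c$ that belongs to exactly one of its two sets. A solution exists, because the links lead from the empty source to a singleton in row $R$.

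**Lemma 8.** Every black-box reduction from Conveyor to local search has depth $\Omega(\sqrt R)$.

*Proof.* Put $k=\lfloor\sqrt R\rfloor-1$, and consider partial assignments to at most $k$ variables. The assigned shifts link the slots into *chains*. The chain of the source contains no pointer slot, since it does not reach row $R$ and stays within $0\le j\le tR$.

Call the assignment *consistent* if the chains can be labelled by sets in agreement with all assigned slot variables, using $\emptyset$ for the source chain and singletons for the others. A consistent assignment never certifies a solution. Consistency has two further properties.

*It survives forgetting a variable.* The only nontrivial case is forgetting a shift that splits the source chain. The detached part has at most $k$ assigned bits, all zero, so some singleton label fits it.

*A consistent assignment of size less than $k$ extends consistently to any further variable.* For a slot variable, answer according to the label. For a shift, call a chain *touched* if it contains the source or an assigned slot variable. There are at most $k+1$ touched chains, so at most $(k+1)^2\le R$ values of the shift would join two of them. Choose another value. Each merged chain inherits the label of its touched part, if it has one.

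A reduction to local search gives, for each node $v$, trees of depth $D$ for a potential $p(v)$, a successor $n(v)$ and an output $o(v)$. The output must be a solution whenever $p(n(v))\ge p(v)$.

Suppose that $4D+3\le k$. Among all nodes $v$ and all consistent branches of the tree for $p(v)$, choose one with the least value. Extend it consistently to evaluate $n(v)$, $p(n(v))$ and $o(v)$, and to query the at most three variables needed to check $o(v)$. The branch taken for $p(n(v))$ is consistent on its own, so $p(n(v))\ge p(v)$. The extended assignment therefore certifies a solution, a contradiction. ∎

### 4.2 The embedding

Slot position $j$ occupies the interval $y\in[j,j+1]$, with local coordinate $u$. For $c\in[R]$, let $u_c=\frac13+\frac{c-1/2}{3R}$. Define a flat-topped profile with one spike for each element of $C$,
$$m_C(u)=S(3u)S(3-3u)+\sum_{c\in C}S(1-6R|u-u_c|),$$
and *hills*
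$$n_c(u)=2S\Big(\frac u{u_c}\Big)S\Big(\frac{1-u}{1-u_c}\Big),\qquad n_*(y)=S\Big(1-\frac{|y-\frac12|}{10R^2}\Big).$$

Let $B=4R+4$ and $Y=[-R-1,\ R^2+R+2]$. We build $g:[0,B]\times Y\to[0,2]$ in phases of unit length in $x$, each with local time $\tau$. To *blend* from one profile to another means to give them weights $1-S(\tau)$ and $S(\tau)$. Profiles that are not mentioned stay fixed.

1. **Open.** Blend from $n_*$ to the profile that is $m_\emptyset$ at position 0 and zero elsewhere.
2. For $t=0,\dots,R$, perform the following phases, omitting the first two when $t=0$.
   - **Shift.** Translate the whole profile by $\sigma_tS(\tau)$.
   - **Rewrite.** In each occupied position $j$, blend from $m_{C_{t-1}(j-\sigma_t)}$ to $m_{C_t(j)}$.
   - **Grow.** Each unoccupied slot of row $t$ has $j<0$ or $j>tR$, so it has a pointer $c$. There, blend from 0 to $n_c$.
   - **Shape.** In the same slots, blend from $n_c$ to $m_{\{c\}}$.
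3. **Close.** In each slot of row $R$, blend from $m_{\{c\}}$ to $n_c$.

Put $Q(g)=2(g-1)^2-1$, so that $Q(0)=Q(2)=1$ and $Q(1)=-1$. Define
$$F(x,y)=(4B+4)\,g+x\,Q(g).$$
Then
$$F_y=\Lambda g_y,\qquad F_x=\Lambda g_x+Q(g),\qquad\text{where }\Lambda=4B+4+xQ'(g)\ge4.$$
The function $F$ is $C^2$, with derivatives up to order two bounded by $R^{O(1)}$. Evaluating $F$ and $\nabla F$ takes $O(1)$ Conveyor queries.

A *mismatch rectangle* is the product of a Rewrite phase with the support of a spike that changes during that phase. Each one names a Conveyor solution.

**Lemma 9.** At a point outside the mismatch rectangles with $g_y=0$, we have $|F_x|\ge\frac18$. Moreover, $F_x=-1$ if $x=0$, and $F_x=1$ if $x=B$.

*Proof.* For a fixed or translating profile, $g_y=0$ implies $g_x=0$ and $g\in\{0,1,2\}$. So $F_x=\pm1$.

In Open, Shape and Close, we blend a hill $n$ with a profile $m$. Their derivatives never have opposite signs, and $n'=0$ implies $m'=0$ and $m=n$. So $g_y=0$ only at an end of the phase or where $n'=0$. Again $g_x=0$ and $g\in\{0,1,2\}$. At $x=0$, the only such value is $g=1$. At $x=B$, the values are 0 and 2.

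In Grow, either $g=g_x=0$, or we are at the peak of a hill, where $F_x=2\Lambda S'+Q(2S)$. If $\min(S,1-S)\le\frac18$, then $Q(2S)\ge\frac18$. Otherwise, unimodality of $S'$ gives $S'\ge2\min(S,1-S)\ge\frac14$, so $F_x\ge1$. ∎

*Proof of Theorem 2(b).* Let $(x,y)$ have gap at most $\delta$, with $\delta$ small. Then $|g_y|\le\delta$. This is immediate at distance at least 1 from the ends of $Y$. Near the ends, it holds because $g_y$ is zero or points inward.

We claim that $(x,y)$ is within $R^{O(1)}\delta^{\Omega(1)}$ of a mismatch rectangle or of a zero of $g_y$. Outside the mismatch rectangles, $g_y$ is a sum of at most two terms of the same sign. Each term is a time factor ($1$, $S$ or $1-S$) times the derivative of a profile. Each factor is a piecewise polynomial whose nonzero pieces vanish to order at most 11, on length scales between $R^{-O(1)}$ and $R^{O(1)}$. So a factor of size $O(\sqrt\delta)$ has a zero within the claimed distance.

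This settles the case of one term. With two terms, we are blending a hill $n$ and a profile $m$. If $|n'|\le\sqrt\delta$, we are near a zero of $n'$, which is also a zero of $m'$. Otherwise the hill's weight is at most $\sqrt\delta$ and $|m'|\le2\delta$, so we are near a point where both vanish. This proves the claim.

If $x$ is within $\sqrt\delta$ of 0 or $B$, the hill's weight is close to 1. In that case, the nearby zero can be taken on the corresponding side of the box.

Choose $\delta=R^{-C}$ for a large constant $C$. Suppose that $(x,y)$ is farther than $1/(10R)$ from every mismatch rectangle. By Lemma 9 and the Lipschitz bound on $\nabla F$, we have $|F_x(x,y)|\ge\frac1{16}$. The sign is negative if $x\le\sqrt\delta$ and positive if $x\ge B-\sqrt\delta$. So the minimizer gains at least $\sqrt\delta/16>\delta$, a contradiction.

Hence every $\delta$-stationary point yields a Conveyor solution after $O(1)$ queries. After rescaling, $\varepsilon=R^{-O(1)}$. A reduction of depth $D$ from MinMax$(1,1)$ to local search would give one of depth $O(D)$ for Conveyor. By Lemma 8, $D=\Omega(\sqrt R)=\varepsilon^{-\Omega(1)}$. ∎
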